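\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Conn}{\cM_{\mathrm{conn}}}
\newcommand{\Rep}{\cM_{\mathrm{Rep}}}
\newcommand{\Higgs}{\cM_{\mathrm{Higgs}}}
\newcommand{\Hod}{\cM_{\mathrm{Hod}}}
\newcommand{\MDH}{\cM_{\mathrm{DH}}}
\newcommand{\Hbar}{\overline{\cH}}
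\newcommand{\Ebar}{\overline{\cE}}
\newcommand{\wt}{\widetilde}
\newcommand{\longto}{\longrightarrow}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Morphisms between moduli spaces of connections]
{Rigidity theorem for morphisms\\between moduli spaces of connections}
\author{Claude}
\date{Autonomous unpublished manuscript}


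\begin{abstract}
Consider a morphism of algebraic varieties from a component of the moduli
space of holomorphic $G$--connections on a compact Riemann surface $X$ of
genus at least two, with $G$ semisimple, to a moduli space of flat
connections on an arbitrary smooth projective variety $Y$. We prove that it
is also algebraic as a map of character varieties, and that it extends to a
holomorphic map of Deligne--Hitchin moduli spaces which preserves twistor
lines. The reason is that, for simple $G$, every such morphism is a direct
summand of an integral transform whose kernel is a perverse sheaf on
$Y\times X^n$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a compact connected Riemann surface $X$ whose genus $g$ is at least two,
a nontrivial connected semisimple complex group $G$, and an element
$d\in\pi_1(G)$. Holomorphic $G$--connections of topological type $d$ on $X$
have a quasiprojective moduli space $\Conn^d(X,G)$. Its points are also the
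points of the character variety $\Rep^d(X,G)$, and of the moduli space
$\Higgs^d(X,G)$ of Higgs bundles. The first identification is not algebraic,
and the second is not even holomorphic. Both are built into the
Deligne--Hitchin moduli space $\MDH^d(X,G)\longto\CC\PP^1$ with its twistor
lines.

Biswas, G\'omez and Hoffmann \cite{BGH} proved Torelli theorems for
$\Higgs^d(X,G)$ and $\MDH^d(X,G)$. These are statements about isomorphisms.
For abelian cohomology one understands all morphisms: a morphism between the
moduli spaces of rank one connections on two curves is, up to a translation,
induced by a morphism of Hodge structures, and hence by an algebraic
correspondence. We prove a nonabelian counterpart of this fact.

Let $Y$ be a smooth projective variety, let $G'$ be a reductive group, and let
\[
  f:\Conn^d(X,G)\longto\Conn(Y,G')
\]
be a morphism of algebraic varieties. Nothing is assumed about the dimension
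of $Y$, the size of $G'$, or the image of $f$. Our main result, Theorem
\ref{thm:main}, says that
\begin{itemize}
\item $f$ is algebraic as a map $\Rep^d(X,G)\longto\Rep(Y,G')$, and
\item $f$ extends to a holomorphic map $\MDH^d(X,G)\longto\MDH(Y,G')$ which
sends twistor lines to twistor lines.
\end{itemize}
In particular $f$ is holomorphic on the moduli spaces of Higgs bundles, and it
is totally geodesic for the hyper-K\"ahler metrics. So the bare variety
$\Conn^d(X,G)$ carries all of nonabelian Hodge theory, functorially.

We deduce this from a description of the morphisms, Theorem \ref{thm:kernel}.
If $\fg$ is simple and $G'=\GL_N$, then there is a single semisimple perverse
sheaf $\cK$ on $Y\times X^n$ such that, for every $E$, the local system $f(E)$
is a direct summand of
\[
  \bigoplus_j R^jp_*\big(\cK\otimes\ad(E)^{\boxtimes n}\big),
  \qquad p:Y\times X^n\longto Y,
\]
over a dense open subset of $Y$. The integer $n$ depends only on $g$ and $G$.
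Two consequences are a Torelli theorem for $\Conn^d(X,G)$ for every semisimple
$G$, and the fact that $f$ is constant if $X$ is very general relative to $Y$;
see Corollary \ref{cor:torelli} and Corollary \ref{cor:general}.

The key technical result is Proposition \ref{prop:homogeneous}. The boundary
of $\Conn^d(X,G)$ is swept out by Hitchin fibers, and the proposition says
that a family of connections on $Y$ parametrized by $\Conn^d(X,G)$ can be
made to degenerate to a homogeneous vector bundle on the general Hitchin
fiber. Section \ref{sec:kernel} converts this into the holonomicity of a
kernel.

For $G=\SL(r,\CC)$, Torelli theorems for the Deligne--Hitchin space and for
the moduli space of connections are in \cite{BGHL} and \cite{BM}.
Automorphisms were determined in \cite{Ba} for Higgs bundles, and in \cite{BBS}
for connections of rank one. Simpson \cite{Si4} described the subvarieties of
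rank one moduli spaces which are algebraic for two of the three structures; see
also \cite{PT}. Several ideas in the proof have older sources. Lemmas
\ref{lem:firstorder} and \ref{lem:zerofree} are in the spirit of Ueda's work
\cite{Ue}, and Proposition \ref{prop:semistable} uses Langton's modifications
\cite{Lg}. Section \ref{sec:kernel} is modelled on the Fourier--Mukai transform
for $\cD$--modules on abelian varieties, as in \cite{Sc}, and on localization
from the Ran space \cite{Ga}. It uses Deligne's vanishing argument for
symmetric powers \cite{Dr}.

\section{The moduli spaces and their boundary}\label{sec:moduli}

Throughout, $X$, $G$ and $d$ are as above, $\fg$ is the Lie algebra of $G$,
and $Y$ is a connected smooth projective variety over $\CC$.

\subsection{Connections, representations and Higgs bundles}
For a reductive group $G'$ we write $\Conn(Y,G')$, $\Rep(Y,G')$,
$\Higgs(Y,G')$ and $\Hod(Y,G')$ for Simpson's moduli spaces of flat
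connections, representations, Higgs bundles and $\lambda$--connections
\cite{Si2,Si3}. Their points are represented by polystable objects. The
Riemann--Hilbert correspondence identifies the first two as complex spaces. The
function $\lambda:\Hod\longto\CC$ is equivariant for the scaling action of
$\CC^*$. Its zero fiber is $\Higgs$, and the complement is $\Conn\times\CC^*$.
A faithful representation of $G'$ induces finite maps of moduli spaces.

The variety $\Hom^d(\pi_1(X),G)$ of representations of type $d$ is irreducible
\cite{Li} and normal \cite{HSS}, and its very general point has Zariski dense
image. Since $\Hod$ is \'etale locally a product over $\CC$ \cite[\S 9]{Si3},
all four moduli spaces for $(X,G,d)$ are irreducible and normal.

\subsection{Twistor lines}\label{ss:twistor}
A harmonic metric on $E\in\Rep(Y,G')$ writes the flat connection as
$\nabla^u+\theta+\theta^*$, with $\nabla^u$ unitary. For $\lambda\in\CC^*$, let
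$E^\lambda\in\Rep(Y,G')$ be the monodromy of
\[
  \nabla^u+\lambda^{-1}\theta+\lambda\theta^* .
\]
This operation commutes with pullbacks, tensor products and extensions of
the structure group. The space $\MDH(Y,G')$ is glued from the spaces $\Hod$ for
$Y$ and its conjugate along $\CC^*\times\Rep(Y,G')$. The map
$\lambda\mapsto(\lambda,E^\lambda)$ extends to a holomorphic section over
$\CC\PP^1$, the \emph{twistor line} through $E$. Together these sections give a
homeomorphism
\begin{equation}\label{eq:trivialization}
  \CC\PP^1\times\Rep(Y,G')\longto\MDH(Y,G');
\end{equation}
see \cite[\S 4]{Si3}. For $(X,G)$, it is a diffeomorphism over the locus of
irreducible representations whose centralizer is the center of $G$.

\subsection{General Hitchin fibers}\label{ss:hitchin}
\emph{From here to the end of Section \ref{sec:kernel}, $G$ is simple of
adjoint type.} Let $\Phi$ be its set of roots and $\ell$ its rank, and put
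\[
  r=\dim G=|\Phi|+\ell,\qquad m=(g-1)r,\qquad M=\Conn^d(X,G),\qquad F=\CC(M).
\]
The Hitchin map $h:\Higgs^d(X,G)\longto B$ is proper, and $\dim B=m$. We recall
its description over a suitable dense $\CC^*$--stable open subset $U\subset B$;
see \cite[Theorem III.2]{Fa}, \cite{DG} and \cite{DP}.

For $b\in U$ the cameral cover $\wt X_b$ of $X$ is smooth and connected. Every
Higgs bundle with invariant $b$ is stable, has no nontrivial automorphism, and
has everywhere regular Higgs field $\theta$. The map $h$ is smooth over $U$,
and $P_b=h^{-1}(b)$ is a torsor under an abelian variety of dimension $m$. On
$P_b\times\wt X_b$ the universal bundle has a canonical Borel reduction which
contains $\theta$. Let $\cL_\alpha$ be the line bundle which this reduction
associates to $\alpha\in\Phi$. The pullback of the adjoint bundle then has a
$\theta$--invariant filtration with quotients $\cL_\alpha$ and
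$\cO^{\oplus\ell}$, on which $\theta$ acts by sections $\theta_\alpha$ of the
pullback of $K_X$ and by $0$. The restrictions of the $\cL_\alpha$ to
$\{z\}\times\wt X_b$ determine $z\in P_b$ up to finitely many choices. Pullback
by the Weyl group permutes them, up to twists which do not depend on $z$.

We regard $\theta_\alpha$ as a map $\wt X_b\longto T^*X$, and put
\[
  S_b=\bigcup_{\alpha\in\Phi}\theta_\alpha(\wt X_b)\subset T^*X .
\]
The $\theta_\alpha$ are nonzero and pairwise distinct, since $\wt X_b$ is
connected and the Weyl group acts irreducibly on the Cartan subalgebra. So the
reduced curve $S_b$ has degree $|\Phi|$ over $X$. The characteristic polynomial
of $\ad(\theta)$ defines a finite map on $B$, and we shrink $U$ to a union of
its fibers. As $0$ is always an eigenvalue of multiplicity at least $\ell$, we
obtain:
\begin{equation}\label{eq:saturated}
\begin{minipage}{.86\textwidth}
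Given $b\in U$, only finitely many $b'\in B$ have an adjoint spectral curve
which contains $S_b$, and all of them lie in $U$.
\end{minipage}
\end{equation}

A vector bundle on $P_b$ is called \emph{homogeneous} if it is an iterated
extension of line bundles in $\Pic^0(P_b)$. Its cohomology vanishes unless one
of these line bundles is trivial.

\begin{lemma}\label{lem:cameral}
Let $b\in U$ and $\alpha\in\Phi$. The line bundles
$\cL_{\alpha,\tilde x}=\cL_\alpha|_{P_b\times\{\tilde x\}}$, for
$\tilde x\in\wt X_b$, lie in $\Pic^0(P_b)$, and their differences generate this
abelian variety.
\end{lemma}
\begin{proof}
For the first assertion we may take $\alpha$ simple, and treat one point
$\tilde x$. Choose a zero of $\theta_\alpha$. There the $\alpha$--component of
$\theta$ is a well defined section of $\cL_{\alpha,\tilde x}$. If it vanished
somewhere, $\theta$ would lie in a projective line of Borel subalgebras,
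contradicting regularity. So $\cL_{\alpha,\tilde x}$ is trivial.

If the differences generate a proper abelian subvariety, then by duality the
class of $\cL_\alpha|_{\{z\}\times\wt X_b}$ is constant for $z$ in a
subvariety of $P_b$ of positive dimension. The same then holds for the Weyl
orbit of $\alpha$. This orbit spans the root lattice rationally, so it holds
for all roots. But these classes determine $z$ up to finitely many choices.
\end{proof}

Let $M^\circ\subset M$ be the locus of irreducible connections without
nontrivial automorphisms. The open subset
\[
  \cH=(M^\circ\times\CC^*)\cup\cH_0\subset\Hod^d(X,G),\qquad \cH_0=h^{-1}(U),
\]
is $\CC^*$--stable and smooth over $\CC$. It carries a universal object. Let
$\cE$ denote the universal adjoint bundle on $\cH\times X$, with its
$\lambda$--connection $\lambda\nabla$.

\subsection{Simpson's compactification}\label{ss:compact}
The quotient
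\[
  \overline M=\big(\Hod^d(X,G)\smallsetminus h^{-1}(0)\big)/\CC^*
\]
is a normal projective variety containing $M$; see \cite[\S\S 10--11]{Si3}, and
\cite{dCZ} for projectivity in the case of $\GL(\fg)$, over which $\overline M$
is finite. The boundary $D=\overline M\smallsetminus M$ is irreducible, and $h$
induces a map $\bar h$ from $D$ to the weighted projective space $\PP(B)$. Since
$D$ is cut out by $\lambda$, which has weight one, it is $\mathbb Q$--Cartier
and $D|_D=\bar h^*\cO(1)$. Hence $D$ is nef, and $D^{m+1}$ is numerically zero.

The $\CC^*$--action scales the symplectic form of $\cH_0$ with weight one. So
the fixed locus of any $t\ne1$ is isotropic, and has dimension at most $m$.
Only finitely many $t$ have fixed points in $\cH_0$. Therefore $\CC^*$ acts
freely at all but finitely many points of a general $P_b$. Near the free
points, $\cH\longto\overline M$ is a principal $\CC^*$--bundle, and $\overline M$
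and $D$ are smooth.

\section{Families of connections near a Hitchin fiber}\label{sec:families}

We begin with two ways in which $\cH$ fails to be a product near $P_b$.

\begin{lemma}\label{lem:firstorder}
A regular function on $\cH_0$ which extends to the subscheme $\{\lambda^2=0\}$
of $\cH$ is constant.
\end{lemma}
\begin{proof}
We work analytically. The obstruction to extending functions is a derivation
$\cO_U=h_*\cO\longto R^1h_*\cO$. It induces linear maps
\[
  \kappa_b:T_b^*U\longto H^1(P_b,\cO)
\]
between spaces of dimension $m$. It suffices to show that they are injective,
or equivalently surjective.

Fix $\alpha\in\Phi$ and a general $\tilde x\in\wt X_b$, so that
$\theta_\alpha(\tilde x)$ is a simple eigenvalue of $\ad(\theta)$. Let $x$ be a
local coordinate on $X$ there. Near $(b,\tilde x)$, write this eigenvalue as
$a(b,x)\,dx$; its eigenline bundle is $\cL_\alpha$. The local lifts of
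$\cL_\alpha$ to a subbundle of $\cE/\lambda^2\cE$ form a torsor under the
homomorphisms from $\cL_\alpha$ to the quotient of $\cE/\lambda\cE$ by
$\cL_\alpha$. Changing a lift by $\varphi$ changes its failure to be invariant
under $\lambda\nabla$ by $(\ad(\theta)-a)\varphi$. As $\ad(\theta)-a$ is
invertible on the quotient, there is a unique invariant lift. Choose local
frames $e_i$ of it, with $e_j=g_{ij}e_i$ and
$\lambda\nabla_{\partial_x}e_i=a_ie_i$. Then each $a_i$ extends $a$, and
\[
  a_j-a_i=\lambda\,\partial_x\log g_{ij}.
\]
So $\kappa_b$ maps the differential of $a(\cdot,x)$ to the derivative of
$\tilde x\mapsto\cL_{\alpha,\tilde x}$. These derivatives span $H^1(P_b,\cO)$,
by Lemma \ref{lem:cameral}.
\end{proof}

\begin{lemma}\label{lem:zerofree}
Let $\delta\neq0$ be a holomorphic function on $\cH\smallsetminus\cH_0$. Assume
that a bound $\log|\delta|\le C/|\lambda|$ holds near each point of $\cH_0$.
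Then the inclusion $P_b\longto\cH$ is homotopic to a map into
$\{\lambda\neq0,\ \delta\neq0\}$.
\end{lemma}
\begin{proof}
Choose balls $U_1\Subset U_2\Subset U_3\Subset U$ with coordinates
$b_1,\dots,b_m$. By Ehresmann's theorem we may regard the nearby parts of the
fibers of $\lambda$ as a smooth family of complex structures $J_\lambda$ on the
manifold $h^{-1}(U_3)$. A K\"ahler form on $\cH$ restricts to K\"ahler forms
$\omega_\lambda$. Let $Z_\lambda$ be the divisor of $\delta$ in the fiber over
$\lambda$. We will find $\lambda\ne0$ and $b\in U_1$ with
$Z_\lambda\cap h^{-1}(b)=\emptyset$; this suffices, since all $P_b$ are
homotopic.

Choose a local holomorphic section $\sigma$ of $\cH\longto\CC$ through
$h^{-1}(U_1)$ on which $\delta$ is not identically zero. Cauchy's inequality for
a nonzero Laurent coefficient of $\delta\circ\sigma$ gives a sequence of values
$\lambda\to0$ along which $|\lambda|\log|\delta(\sigma(\lambda))|$ is bounded
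below. We consider only these values. The plurisubharmonic functions
$|\lambda|\log|\delta|$ on the fibers are locally bounded above, and they do
not tend to $-\infty$ uniformly near $\sigma(0)$. By the compactness theorem
for such functions, applied in a chain of charts, they are bounded in
$L^1_{\mathrm{loc}}$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{eq:area}
  \operatorname{vol}\big(Z_\lambda\cap h^{-1}(U_2)\big)=O(|\lambda|^{-1}).
\end{equation}

Let $\eta=h^*(db_1\wedge\dots\wedge db_m)$. Let $\chi\geq0$ be a smooth function
with compact support in $U_2$ which equals $1$ near $\overline{U_1}$. The form
$(\chi\circ h)\,i^{m^2}\eta\wedge\bar\eta\wedge\omega_\lambda^{m-1}$ is closed
and has compact support, so its integral over the principal divisor $Z_\lambda$
vanishes. The component $\eta^{m-j,j}$ of $\eta$ with respect to $J_\lambda$ is
$O(|\lambda|^j)$. Hence the $(m,m)$--component of $\eta\wedge\bar\eta$ is
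$\eta^{m,0}\wedge\overline{\eta^{m,0}}+O(|\lambda|^2)$. Using \eqref{eq:area},
we conclude that
\begin{equation}\label{eq:horizontal}
  \int_{Z_\lambda}(\chi\circ h)\,|\eta^{m,0}\wedge\xi|^2\,d\mathrm{vol}
  =O(|\lambda|),
\end{equation}
where $\xi$ is a unit conormal of type $(1,0)$ to $Z_\lambda$.

Cover $h^{-1}(\overline{U_1})$ by relatively compact parts of finitely many
small holomorphic charts $(u_1,\dots,u_m,z_1,\dots,z_m,\lambda)$ of $\cH$, in
which $\chi\circ h=1$, and $u=h$ for $\lambda=0$. On the fiber over $\lambda$ we
then have
\[
  u=h+O(|\lambda|),\qquad
  du_1\wedge\dots\wedge du_m=\eta^{m,0}+O(|\lambda|).
\]
Write $\xi=\xi'du+\xi''dz$. By \eqref{eq:area} and \eqref{eq:horizontal}, the
integral of $|\xi''|^2$ over $Z_\lambda$ in each chart is $O(|\lambda|)$. So the
Euclidean volume of $Z_\lambda$ in the rescaled coordinates $(u/\lambda,z)$,
which is comparable to
\[
  |\lambda|^{-2m}\int_{Z_\lambda}\big(|\xi''|^2+|\lambda|^2|\xi'|^2\big)\,
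  d\mathrm{vol},
\]
is $O(|\lambda|^{1-2m})$.

Suppose that $Z_\lambda$ meets $h^{-1}(b)$ for all $b\in U_1$. Let $b$ run
through a grid whose mesh is a large constant times $|\lambda|$. In one of the
rescaled charts we get at least $c|\lambda|^{-2m}$ disjoint balls of a fixed
radius with centers on $Z_\lambda$, where $c>0$. By Lelong's inequality, each of
them contains a definite amount of the volume of $Z_\lambda$. This is impossible
for small $\lambda$.
\end{proof}

By a \emph{family of connections on $Y$} we mean an algebraic vector bundle $V$
on $M'\times Y$ with a flat connection $\nabla$ along $Y$, where
$M'\subset M^\circ$ is open with complement of codimension at least two. We
extend $V$ to a reflexive sheaf with connection on $M^\circ\times Y$. The family
is \emph{simple} if its generic member $V_F$ is a simple connection on $Y_F$.

A \emph{lattice} for $V$ is a $\CC^*$--equivariant reflexive sheaf $\cV$ on
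$\cH\times Y$ which extends the pullback of $V$ to $\{\lambda\ne0\}$, and which
is preserved by $\lambda\nabla$. Let $\nu$ be the order of vanishing along
$\cH_0\times Y$. By \S\ref{ss:compact}, it restricts on $F(Y)$ to the order along
$D\times Y$. Choose $\varpi\in F$ with $\nu(\varpi)=1$. Since reflexive sheaves
are determined in codimension one, lattices correspond to those lattices in the
generic fiber of $V$, over the valuation ring of $F(Y)$, which are preserved by
$\varpi\nabla$.

\begin{proposition}\label{prop:lattice}
Every family of connections on $Y$ has a lattice.
\end{proposition}
\begin{proof}
Choose \'etale coordinates on an open subset $Y'\subset Y$. It suffices to find,
for each coordinate vector field $\partial$, a lattice over the valuation ring
which is preserved by $\varpi\nabla_\partial$. Indeed, these commuting
operators then have bounded powers, so applying all monomials in them to one
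lattice generates an invariant one.

Let $N$ be the rank of $V$. Choose a cyclic vector $v$ for $\nabla_\partial$ over
$F(Y)$, and write
\[
  \nabla_\partial^Nv=\sum_{i<N}a_i\nabla_\partial^iv,\qquad
  s=\max_i\frac{-\nu(a_i)}{N-i}.
\]
If $s\le1$, the vectors $(\varpi\nabla_\partial)^iv$ with $i<N$ span the required
lattice. Suppose $s=e'/e>1$, with positive integers $e,e'$. On the smooth cover
$\cH'$ of $\cH$ given by $\tau^e=\lambda$, put $\mu=\tau^{e'}$. Extend $V$ to a
reflexive sheaf $\cV'$ on $\cH'\times Y'$ whose stalk at the generic point of
$\{\tau=0\}$ is spanned by the $(\mu\nabla_\partial)^iv$ with $i<N$. Then
$\mu\nabla_\partial$ preserves $\cV'$, and it acts linearly on $\cV'/\mu\cV'$.

The sheaf $\cV'$ is locally free outside codimension three. Hence the
coefficients $\mu^{N-i}a_i$ of the characteristic polynomial of this linear map
are regular on the scheme $\{\mu=0\}$ outside codimension two. As this scheme is
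Cohen--Macaulay, they are regular on all of it. Take an index $i$ for which the
maximum $s$ is attained. Then $\mu^{N-i}a_i=\lambda^{-\nu(a_i)}a_i$ restricts,
for general $y\in Y'$, to a nonzero function of positive weight on
$\cH_0\times\{y\}$. It is thus nonconstant, and it extends to $\{\tau^{e+1}=0\}$.
The structure sheaf of the latter scheme is
\[
  \cO_\cH/\lambda^2\ \oplus\bigoplus_{0<j<e}\tau^j\,\cO_\cH/\lambda .
\]
Projecting to the first summand, we contradict Lemma \ref{lem:firstorder}.
\end{proof}

Fix an ample class $A$ on $\overline M$. Its pullback polarizes each $P_b$.

\begin{proposition}\label{prop:semistable}
A simple family $V$ has a lattice $\cV$ whose restriction to $P_b\times\{y\}$ is
slope semistable for general $(b,y)\in U\times Y$.
\end{proposition}
\begin{proof}
Let $\wt M\longto\overline M$ be a projective resolution which is an isomorphism
where $\overline M$ and $D$ are smooth, such that the strict transform $D_1$ of
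$D$ is smooth. We keep the names $D$ and $A$ for the pullbacks of these nef
classes. Let $\Gamma$ be a general complete intersection curve, for a multiple of
$A$, in a general fiber of $\bar h$. By \S\ref{ss:compact} it meets no component
of $\wt M\smallsetminus M^\circ$ other than $D_1$. Therefore
\[
  \gamma:=D^mA^{m-1}=D_1\cdot D^{m-1}A^{m-1}
\]
is a positive multiple of $[\Gamma]$. Since $D\cdot\gamma=0$, every divisor
supported outside $M^\circ$ has degree zero on $\gamma$.

We extend the ground field to $\CC(Y)$, and view $V$ as a sheaf on $M^\circ$, of
rank $N$. Let $\wt V$ be any reflexive extension to $\wt M$, and let $V_1$ be its
maximal destabilizing subsheaf with respect to $\gamma$. Each $\nabla_\partial$
induces a linear map $V_1\longto(\wt V/V_1)(Z)$, for a divisor $Z$ supported
outside $M^\circ$. As $Z\cdot\gamma=0$, this map vanishes. So $V_1$ is generically
a subconnection, and simplicity shows that $\wt V$ is $\gamma$--semistable.

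We use Bogomolov's inequality for nef classes \cite[Theorem 3.2]{La}: if a torsion
free sheaf of rank $N$ is semistable for a numerically nonzero curve class
$A_1A_2\cdots A_j$ with all $A_i$ nef, then its discriminant
$\Delta=2Nc_2-(N-1)c_1^2$ satisfies $\Delta\cdot A_2\cdots A_j\ge0$. It gives
\begin{equation}\label{eq:bogomolov}
  \Delta(\wt V)\cdot D^{m-1}A^{m-1}\ge0 .
\end{equation}
These numbers have bounded denominators. Among the extensions whose stalk at the
generic point of $D_1$ is preserved by $\varpi\nabla$, which exist by Proposition
\ref{prop:lattice}, choose $\wt V$ with \eqref{eq:bogomolov} minimal.

Suppose that $\wt V|_{D_1}$ is unstable on the generic fiber of $\bar h$. On that
fiber, off finitely many points, $\nabla_\partial$ induces a linear map
$\wt V|_{D_1}\longto\wt V(D_1)|_{D_1}$. It respects the maximal destabilizing
subsheaf, because $D_1\cdot\Gamma=0$. Extend the quotient by this subsheaf to a
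torsion free quotient $Q$ of $\wt V|_{D_1}$, of rank $N'$. The kernel $\wt V'$ of
$\wt V\longto Q$ is again one of the extensions under consideration. With $\iota$
the inclusion of $D_1$, Grothendieck--Riemann--Roch gives
\[
  \Delta(\wt V')-\Delta(\wt V)
  =2\iota_*\big(Nc_1(Q)-N'c_1(\wt V)|_{D_1}\big)-N'(N-N')D_1^2 .
\]
Its product with $D^{m-1}A^{m-1}$ is a positive multiple of
$N\deg_\Gamma Q-N'\deg_\Gamma\wt V<0$, contradicting minimality.

Let $\cV$ be the lattice given by $\wt V$. Semistability is an open condition, and
it is preserved by pullback along the finite map from $P_b$ to the fiber of
$\bar h$. So $\cV$ has the required property.
\end{proof}

Put $\FF=\CC(\cH)=F(\lambda)$.

\begin{proposition}\label{prop:homogeneous}
Let $V$ be a simple family. There is a $\CC^*$--equivariant reflexive sheaf $\cW$
on $\cH\times Y$, with a flat $\lambda$--connection along $Y$, such that:
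\begin{enumerate}
\item the connection $\cW_\FF$ is a nonzero direct sum of copies of $V_\FF$;
\item for $(b,y)$ in a dense open subset $\Omega\subset U\times Y$, the sheaf
$\cW/\lambda\cW$ is locally free along $P_b\times\{y\}$, and its restriction to
$P_b\times\{y\}$ is homogeneous.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\cV$ as in Proposition \ref{prop:semistable}, and a general point
$y_0\in Y$. Write $\cV_{y_0}$ for the pullback of $\cV|_{\cH\times\{y_0\}}$ to
$\cH\times Y$. Let $\mathfrak E=\End(V_F,\nabla)$, a division algebra, and let
\[
  \cW\subset\mathcal{H}om(\cV_{y_0},\cV)
\]
be the saturated subsheaf of maps which are generically $\mathfrak E$--linear.
It is reflexive, it is preserved by $\lambda\nabla$, and it satisfies (1).

The monodromy of $V$ along a loop $c$ based at $y_0$ is a holomorphic section
$s_c$ of $\cW$ over $M^\circ\times\{y_0\}$. For very general $E\in M^\circ$ the
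connection $V_E$ is obtained from $V_F$ by descent to a countable field and
extension of scalars. So it is semisimple, with endomorphism algebra induced by
$\mathfrak E$. By the double centralizer theorem, the $s_c(E)$ span the fiber of
$\cW$, and this fiber is a semisimple algebra. Choose loops $c_i$ for which the
$s_{c_i}(E)$ form a basis. Then
\[
  \delta=\det\big(\tr(s_{c_i}s_{c_j})\big)
\]
is a nonzero holomorphic function on $M^\circ$. Where $\delta\ne0$ and $V$ is
locally free, the $s_{c_i}$ span a subbundle of $\End(V_{y_0})$, which must be
$\cW$. By reflexivity they trivialize $\cW$ on all of
$\{\delta\ne0\}\times\{y_0\}$. By parallel transport, $\cW$ is locally free on
$\{\delta\neq0\}\times Y$.

We check that the pullback of $\delta$ to $\cH\smallsetminus\cH_0$ satisfies the
bound in Lemma \ref{lem:zerofree}. It is a polynomial in traces of monodromies
along loops, which we may move into a general complete intersection curve
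$Y_1\subset Y$. The points $z\in\cH$ such that $\cV$ is not locally free along
$\{z\}\times Y_1$ form a closed subset $\Sigma$ of codimension at least two. Near
$\cH_0\smallsetminus\Sigma$, the connection matrices along these loops are
$O(|\lambda|^{-1})$ in local frames of $\cV$, so Gronwall's inequality gives the
bound. A point of $\cH_0\cap\Sigma$ is the center of a small disc in $\cH_0$
whose boundary avoids $\Sigma$. The maximum principle, on the translates of this
disc in a chart containing $\lambda$ as a coordinate, gives the bound near such a
point too.

By Lemma \ref{lem:zerofree}, the Chern classes of $\cW$ in rational cohomology
therefore vanish on $P_b\times\{y\}$. Let $W_0$ be the restriction of $\cW$ to
$P_b\times\{y\}$, for general $(b,y)$. Since $\cW/\lambda\cW$ is torsion free,
$W_0$ is torsion free and equals the derived restriction. So it has vanishing
rational Chern classes. Outside codimension two, $W_0$ is a subsheaf of the sheaf
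of homomorphisms from $\cV|_{P_b\times\{y_0\}}$ to $\cV|_{P_b\times\{y\}}$,
because $\cW$ is saturated. These two sheaves are semistable of the same slope.
Hence $W_0$, which has degree zero, is semistable.

By \cite[Theorem 2]{Si1}, a semistable torsion free sheaf with vanishing rational
Chern classes is an iterated extension of stable vector bundles with vanishing
Chern classes. These come from irreducible unitary representations of the abelian
group $\pi_1(P_b)$, so they lie in $\Pic^0(P_b)$. With generic flatness, this
proves (2).
\end{proof}

\section{A holonomic kernel}\label{sec:kernel}

In this section $V$ is a simple family, and $\cW$ and $\Omega$ are as in
Proposition \ref{prop:homogeneous}. We construct a $\cD$--module by integrating
$V\boxtimes\cE\boxtimes\dots\boxtimes\cE$ over a compactification of $M^\circ$.
We can control it only along general Hitchin fibers, but that will be enough.

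\subsection{Semiclassical supports}\label{ss:SS}
For a smooth variety $T$, let $\cR_T=\bigoplus_i\lambda^i\cD_{T,\le i}$ be the
Rees algebra of $\cD_T$. Then $\cR_T/\lambda\cR_T$ is the algebra of functions on
$T^*T$. Let $\fo\supset\CC$ be a discrete valuation ring with valuation $\nu$,
fraction field $L$ and residue field $\kappa$, and let $\lambda\neq0$ be an
element of its maximal ideal. A coherent $\cD$--module $Q$ on $T_L$ is generated
over $L$ by a coherent submodule $Q^+$ over $\cR_T\otimes_{\CC[\lambda]}\fo$. Put
\[
  \SSu_\lambda(Q)=\operatorname{Supp}(Q^+\otimes_\fo\kappa)\subset T^*T_\kappa .
\]
Any two choices of $Q^+$ are commensurable. So, just as for characteristic
varieties, this set and the multiplicities of its components do not depend on
$Q^+$, and $\SSu_\lambda$ turns short exact sequences into unions. If $Q$ is
defined over $\CC$, a good filtration shows that
$\SSu_\lambda(Q)=\Ch(Q)_\kappa$.

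Suppose that $T=X$ and that $Q$ is a connection. Fix a nonzero rational vector
field $\partial$ on $X$ over $\CC$, and extend $\nu$ to $L(X)$ as the order along
$X_\kappa$. For a rational section $v$ of $Q$, let
\[
  \mathsf L_v=\sum_i c_i(\lambda\partial)^i,\qquad \min_i\nu(c_i)=0,
\]
be an operator of least order killing $v$. The cyclic module with this one
relation has no $\fo$--torsion, since $\cR_X\otimes\kappa$ is a domain. So over
the generic point of $X$, the reduction of $\mathsf L_v$ cuts out $\SSu_\lambda$
of the submodule generated by $v$, with multiplicities.

\subsection{Extending the universal bundle}

\begin{lemma}\label{lem:extension}
There are an irreducible $\CC^*$--equivariant compactification $\Hbar$ of $\cH$,
projective over $\CC$, and an extension of $\cE$ to an equivariant coherent
$\cO_{\Hbar}\otimes_{\CC[\lambda]}\cR_X$--module $\Ebar$, with the following
property. For $z\in\Hbar_0=\{\lambda=0\}$, let $C_z\subset T^*X$ be the support
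of the fiber of $\Ebar$ over $z$. If $z\notin\cH_0$, then $C_z$ contains no curve
$S_b$ with $b\in U$.
\end{lemma}
\begin{proof}
Start with any equivariant compactification that is projective over $\CC$, and
any equivariant $\cO$--coherent extension $\cE'$ of $\cE$. Let $\cR_{\le r}$
consist of the operators of order at most $r$ in $\cR_X$. The surjection
$\cR_{\le r}\otimes\cE'\longto\cE$ defines a section over $\cH$ of a relative
Quot scheme. Let $\Hbar$ be its closure. Over $\Hbar$ we get a subsheaf
$\mathcal I\subset\cR_{\le r}\otimes\cE'$ with flat quotient. Put
\[
  \Ebar=(\cR_X\otimes\cE')/\cR_X\,\mathcal I .
\]
This restricts to $\cE$ over $\cH$.

Let $z\in\Hbar_0\smallsetminus\cH_0$. Choose a map $\Spec\fo\longto\Hbar$, with
$\kappa=\CC$, which sends the closed point to $z$ and the generic point into
$M^\circ\times\CC^*$. Let $E$ be the resulting $G$--connection on $X_L$. For a
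section $v$ of $\cE'_\fo$ at the generic point of $X_\kappa$, the element
$\mathsf L_v\otimes v$ maps to zero in $\ad(E)$. By flatness, it lies in the image
of $\mathcal I$. So the reduction of $\mathsf L_v$ kills the image of $v$ in the
fiber of $\Ebar$. These images generate that fiber. Hence
$C_z\subset\SSu_\lambda(\ad E)$ over the generic point of $X$, and it remains to
show that $S_b\not\subset\SSu_\lambda(\ad E)$ for $b\in U$.

Since $\overline M$ is proper, after a finite extension of $\fo$ there is a nonzero
$\mu\in\fo$ such that $(E,\mu\nabla)$ extends to a $\mu$--connection on $X_\fo$,
and such that either $\mu$ is a unit, or the Higgs field $\theta$ on the closed
fiber is not nilpotent.

Assume $\nu(\mu)\le\nu(\lambda)$. Then $(E,\lambda\nabla)$ extends over $\fo$ as
well. Let $b'\in B$ be the invariant of its closed fiber, so that
$\SSu_\lambda(\ad E)$ is the adjoint spectral curve of $b'$. If $b'$ were in $U$,
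this extension would be a map $\Spec\fo\longto\cH$, and separatedness would give
$z\in\cH_0$. So $b'\notin U$, and \eqref{eq:saturated} applies.

Assume $\nu(\mu)>\nu(\lambda)$. Let $\sum a_i\partial^i$ be the operator of a
cyclic vector of $\ad(E)$. By \S\ref{ss:SS}, the degree of $\SSu_\lambda(\ad E)$
over $X$, counted with multiplicities, is the largest index $i$ which minimizes
$\nu(a_i)-i\nu(\lambda)$. The multiplicity of the zero section in
$\SSu_\mu(\ad E)$ is the smallest index $j$ which minimizes
$\nu(a_j)-j\nu(\mu)$. Adding the two minimality inequalities gives
$(j-i)(\nu(\mu)-\nu(\lambda))\ge0$, so $i\le j$. But $j$ is the generic
multiplicity of the eigenvalue $0$ of $\ad(\theta)$, which is the dimension of a
proper Levi subalgebra of $\fg$. Every flag variety of $G$ other than a point has
dimension at least $\ell$, so $j\le r-2\ell<|\Phi|$. Thus the degree of
$\SSu_\lambda(\ad E)$ is less than that of $S_b$.
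\end{proof}

Put
\[
  k=(2m+1)|\Phi|,\qquad n=(2g-2)r^2+1 .
\]
Let $I$ be the variety of tuples $(b,\tilde x_1,\dots,\tilde x_k)$ with $b\in U$
and $\tilde x_j\in\wt X_b$. It is irreducible of dimension $m+k$. Each
$\beta\in\Phi^k$ defines maps
\begin{align*}
  e_\beta&:I\longto T^*X^k, &
  (b,\tilde x)&\longmapsto\big(\theta_{\beta_j}(\tilde x_j)\big)_j,\\
  a_\beta&:I\longto\Pic^0(\cH_0/U), &
  (b,\tilde x)&\longmapsto\textstyle\bigotimes_j\cL_{\beta_j,\tilde x_j}.
\end{align*}
Fix $\alpha\in\Phi^k$ in which every root occurs $2m+1$ times, and let $J$ be the
closure of $e_\alpha(I)$. Let $Z_\infty\subset T^*X^k$ be the union of the sets
$C_z^k$ for $z\in\Hbar_0\smallsetminus\cH_0$. It is closed, since $\Hbar_0$ is
projective.

\begin{lemma}\label{lem:J}
One has $\dim J=m+k$ and $J\not\subset Z_\infty$.
\end{lemma}
\begin{proof}
Fix $b\in U$. Then $e_\alpha(\wt X_b^k)$ is a product of $k$ irreducible curves. If
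$C_z\not\supset S_b$, then $C_z$ meets at least $2m+1$ of these curves in finite
sets. So $C_z^k$ meets the product in codimension at least $2m+1$. Since
$\dim\Hbar_0=2m$, a general point of the product lies in $C_z^k$ only if
$C_z\supset S_b$. By Lemma \ref{lem:extension} this point is not in $Z_\infty$. By
\eqref{eq:saturated} its fiber under $e_\alpha$ is finite.
\end{proof}

\subsection{The kernel}
Put $T'=Y\times X^k$ and $T=T'\times X^n$. Let $q$ denote the projection from
$T^*T$, or from $T^*T'$, to $Y\times T^*X^k$.

Extend $\cW$ to an equivariant coherent
$\cO_{\Hbar}\otimes_{\CC[\lambda]}\cR_Y$--module $\overline\cW$; for instance, take
the module generated by an $\cO$--coherent extension inside the direct image of
$\cW$. Form the external product over $\Hbar$
\[
  \cF=\big(\overline\cW\boxtimes\Ebar^{\boxtimes k}\boxtimes\Ebar^{\boxtimes n}\big)
  \big/\text{$\lambda$--torsion}.
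\]
Let $\cF_1$ be its restriction to the fiber $\Hbar_1\supset M^\circ$ over
$\lambda=1$. The \v Cech complex for an affine covering of $\Hbar_1$ defines a
bounded complex of $\cD_T$--modules
\[
  \cQ=R\Gamma(\Hbar_1,\cF_1).
\]

\begin{proposition}\label{prop:char}
The $\cD_T$--modules $H^i(\cQ)$ are coherent. There is a closed subset
$Z\subset Y\times T^*X^k$, not containing $Y\times J$, such that
\[
  \Ch\big(H^i(\cQ)/\cN^i\big)\subset q^{-1}(Z)
\]
for the largest holonomic submodule $\cN^i\subset H^i(\cQ)$.
\end{proposition}
\begin{proof}
Let $\pi$ be the projection along $\Hbar$. Locally on $T$, the module $\cF$ has a
left resolution by finite sums of modules $\cO_{\Hbar}(-j)\otimes\cR_T$. As $\Hbar$
is projective over $\CC$, it follows that the graded $\cR_T$--modules
$R^i\pi_*\cF$ are coherent. Modulo $\lambda$--torsion, $R^i\pi_*\cF$ is the Rees
module of a good filtration on $H^i(\cQ)$. Moreover $(R^i\pi_*\cF)/\lambda$ embeds
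in $R^i\pi_*\cF_0$, where $\cF_0=\cF/\lambda\cF$. So $H^i(\cQ)$ is coherent, and its
characteristic variety lies in the support of $R\pi_*\cF_0$.

Each $a_\beta$ is surjective, by Lemma \ref{lem:cameral} and because $k\ge m$. So
there is a dense open subset $I'\subset I$ on which all fibers of all $a_\beta$
have dimension $k-m$. Let $I''\subsetneq Y\times I$ be the closed set of points
$(y,b,\tilde x)$ with $(b,y)\notin\Omega$ or $(b,\tilde x)\notin I'$. Define $Z$ as
the union of
\begin{itemize}
\item the set $Y\times Z_\infty$,
\item the set where one of the $k$ covectors is zero, and
\item the closures of the sets $(\mathrm{id}\times e_\beta)(I'')$ for
$\beta\in\Phi^k$.
\end{itemize}
By Lemma \ref{lem:J}, none of these contains the irreducible variety $Y\times J$.

We claim that the support of $R\pi_*\cF_0$ has dimension at most $\dim T$ outside
$q^{-1}(Z)$. There the support of $\cF_0$ lies over $\cH_0$, by the definition of
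$Z_\infty$. So it suffices to bound the dimension of the support
\[
  \Lambda\subset U\times\big(T^*T\smallsetminus q^{-1}(Z)\big)
\]
of $Rh_*(\cF_0|_{\cH_0})$. It is quasi-finite over $U\times T$, because $\cF_0$ is
$\cO$--coherent on $\cH_0\times T$.

Consider a point of $\Lambda$ over $(b,y,x,x')\in U\times Y\times X^k\times X^n$,
and let $\xi\in T_x^*X^k$ be its covector along $X^k$. No component of $\xi$ is
zero, so $\xi$ has the form $e_\beta(b,\tilde x)$. As $(y,\xi)\notin Z$, we get
$(b,y)\in\Omega$ and $(b,\tilde x)\in I'$. In particular $\cF_0$ is a vector bundle
along $P_b\times\{(y,x,x')\}$. By base change and Nakayama's lemma, the generalized
$\xi$--eigenbundle of its restriction to $P_b$ has nonzero cohomology. By
\S\ref{ss:hitchin}, this eigenbundle is the tensor product of the homogeneous bundle
\begin{equation}\label{eq:factor}
  \big(\cW_y\otimes\cE_{x'_1}\otimes\dots\otimes\cE_{x'_n}\big)\big|_{P_b}
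\end{equation}
with an iterated extension of line bundles $a_{\beta'}(b,\tilde x)$, where
$\beta'\in\Phi^k$. So one of these is inverse to one of the finitely many line
bundles from which \eqref{eq:factor} is built. For fixed $(b,y,x')$, this confines
$\tilde x$ to a set of dimension at most $k-m$. Hence
\[
  \dim\Lambda\le(m+\dim Y+n)+(k-m)=\dim T,
\]
which proves the claim.

We now use the equidimensionality theorem of Kashiwara and Gabber; see
\cite[\S 2]{Ka} and \cite[Appendix IV]{Bj}. It implies that if a coherent
$\cD_T$--module has no nonzero holonomic submodule, then every irreducible component
of its characteristic variety has dimension greater than $\dim T$. For
$H^i(\cQ)/\cN^i$, the claim forces every component into $q^{-1}(Z)$.
\end{proof}

\subsection{Recovering the family}
The generic point of $M^\circ$ gives an $\FF$--rational point $e$ of
$M^\circ_\FF$. Let $\bE$ be the corresponding adjoint bundle with connection on
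$X_\FF$. It is self-dual, and it is absolutely simple because the very general
monodromy is Zariski dense. For a $\cD_T$--module or complex $Q$, let
\[
  \Psi(Q)=Rp'_*\,\mathrm{DR}_{T/T'}\big(Q_\FF\otimes\bE^{\boxtimes n}\big),
  \qquad p':T\longto T',
\]
be the relative de Rham cohomology, a complex of $\cD$--modules on $T'_\FF$.

\begin{proposition}\label{prop:inversion}
Let $\cN=\bigoplus_i\cN^i$. For every simple subquotient $\bS$ of $V_\FF$, the
connection $\bS\boxtimes\bE^{\boxtimes k}$ is a subquotient of some $H^j\Psi(\cN)$.
\end{proposition}
\begin{proof}
We first prove this with $\cQ$ in place of $\cN$. Interchanging the two direct
images gives $\Psi(\cQ)=R\Gamma(\Hbar_{1,\FF},\cG)$, where $\cG=\Psi(\cF_1)$ is
formed with parameters in $\Hbar_{1,\FF}$. Near $e$, the K\"unneth formula gives
\[
  \cG\cong\big(\cW\boxtimes\cE^{\boxtimes k}\big)\otimes C^{\otimes n},
  \qquad C=R\Gamma_{\mathrm{dR}}(X,\cE\otimes\bE).
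\]
Here $C$ is a perfect complex on $M^\circ_\FF$. Its derived symmetric power
$\Sym^nC$ is a direct summand of $C^{\otimes n}$.

At a geometric point $E'$ with $\ad(E')\not\cong\bE$, the fiber of $C$ has
cohomology only in degree one, of dimension $(2g-2)r^2<n$. So the fiber of
$\Sym^nC$, an $n$th exterior power, is zero there. Only finitely many $E'$ satisfy
$\ad(E')\cong\bE$, because by Zariski density such an isomorphism normalizes $G$ in
$\GL(\fg)$, and the group of outer automorphisms of $G$ is finite. At $e$ the
fiber of $C$ has $H^0\ne0$, so the fiber of $\Sym^nC$ is nonzero. Thus on an
open neighborhood $M''$ of $e$, the complex $\cG$ has the direct summand
\[
  \cG'=\big(\cW\boxtimes\cE^{\boxtimes k}\big)\otimes\Sym^nC,
\]
which is nonzero and supported over $e$. The composition
\[
  R\Gamma_e(\cG')\longto R\Gamma_e(\cG)\longto\Psi(\cQ)\longto
  R\Gamma(M'',\cG)\longto R\Gamma(M'',\cG')
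\]
is an isomorphism. Some cohomology module of $\Sym^nC$ has finite nonzero length.
Hence the fiber $\cW_\FF\boxtimes\bE^{\boxtimes k}$ over $e$ is a subquotient of
some $H^j\Psi(\cQ)$, and so is the simple module $\bS\boxtimes\bE^{\boxtimes k}$.

By the long exact sequences, this simple module is then a subquotient of some
$H^j\Psi(\cN^i)$, or of some $H^j\Psi(Q)$ with $Q=H^i(\cQ)/\cN^i$. We exclude the
second case by applying \S\ref{ss:SS} to the local ring $\fo\subset\FF$ of $\cH$
along $\cH_0$, which has uniformizer $\lambda$.

Choose $Q^+\subset Q_\FF$ as in \S\ref{ss:SS}. By Proposition \ref{prop:char}, a
power of the ideal of $Z$ kills $Q^+/\lambda Q^+$. Form the relative de Rham
cohomology of $Q^+\otimes\cE_\fo^{\boxtimes n}$ along $X^n$, using $\lambda\nabla$.
Its cohomology modules are coherent over $\cR_{T'}\otimes\fo$, since $X^n$ is
projective, and they give $H^j\Psi(Q)$ when $\lambda$ is inverted. Their reductions
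modulo $\lambda$ embed in the cohomology of the reduced complex. On that complex the
functions on $T^*T'$ act through $Q^+/\lambda Q^+$. Therefore
\[
  \SSu_\lambda\big(H^j\Psi(Q)\big)\subset q^{-1}(Z)_\kappa .
\]
On the other hand, $\bS$ inherits from $\cW$ an $\cO$--coherent model over $\fo$, so
$\SSu_\lambda(\bS)$ maps onto $Y_\kappa$. The set $\SSu_\lambda(\bE)$ contains the
curve $S_b$ for the generic point $b$ of $U$. So the closure of the image of
$\SSu_\lambda(\bS\boxtimes\bE^{\boxtimes k})$ in the complex variety $Y\times T^*X^k$
contains $Y\times J$, and it does not lie in $Z$.
\end{proof}

\section{Rigidity and Torelli theorems}\label{sec:theorems}

Now $G$ is again any nontrivial connected semisimple group. Let $\cK$ be a
constructible complex on $Y\times X^n$, and let $p$ be the projection to $Y$.
Stratify $Y\times X^n$ for $\cK$, and choose a dense Zariski open $Y^\circ\subset Y$
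over which $p$ is a locally trivial stratified fibration. For every $G$--local system
$E$ on $X$ we get a local system
\[
  \Psi_\cK(E)=\bigoplus_jR^jp_*\big(\cK\otimes\ad(E)^{\boxtimes n}\big)\big|_{Y^\circ}.
\]
We say that $\cK$ \emph{produces} a semisimple local system $S$ on $Y$ from $E$ if
each irreducible summand of $S|_{Y^\circ}$ is a composition factor of $\Psi_\cK(E)$.
Shrinking $Y^\circ$ does not affect this condition.

We will repeatedly use that a continuous function on an irreducible normal affine
variety is regular if it is integral over the coordinate ring. Indeed, it is
holomorphic on a dense Zariski open subset, and hence everywhere. Its graph is then an
irreducible component of an algebraic set, and it projects bijectively to a normal
variety.

\begin{lemma}\label{lem:closed}
Let $f:\Rep^d(X,G)\longto\Rep(Y,\GL_N)$ be continuous. Suppose that $\cK$ produces
$f(E)$ from $E$ for all $E$ outside countably many proper closed analytic subsets.
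Then it does so for all $E$, and $f$ is algebraic.
\end{lemma}
\begin{proof}
Let $R=\Hom^d(\pi_1(X),G)$. With the universal local system as $E$, the stalk of
$Rp_*(\cK\otimes\ad(E)^{\boxtimes n})$ at a point of $Y^\circ$ is a perfect complex of
$\cO(R)$--modules, compatible with derived specialization. Each
$u\in\CC[\pi_1(Y^\circ)]$ acts on it. Let $\Sigma_u\subset R\times\CC$ be the support
of the cone of $u-t$, where $t$ is the coordinate on $\CC$. It is closed and finite
over $R$, and its fiber over $E$ is the set of eigenvalues of $u$ on $\Psi_\cK(E)$.

By the density theorem, $\cK$ produces $f(E)$ from $E$ if and only if, for every $u$,
the eigenvalues of $u$ on $f(E)$ lie in this fiber. That is a closed condition on
$E\in R$, so it holds everywhere. In particular the trace of $u$ on $f(E)$ is a
continuous function which is integral over $\cO(R)$, and hence regular. These traces
generate the coordinate ring of $\Rep(Y,\GL_N)$, since $\pi_1(Y^\circ)$ maps onto
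$\pi_1(Y)$.
\end{proof}

Next we recall results of Sabbah and Mochizuki \cite{Sa,Mo1}; see also
\cite[Chapters 18 and 19]{Mo2}. A semisimple perverse sheaf $\cK$ on a projective
manifold is the de Rham complex of the fiber at $\lambda=1$ of a polarizable regular
pure twistor $\cD$--module of weight zero, purely imaginary in the terminology of
\cite{Mo1}. This module is unique up to isomorphism. Let $\cK^\lambda$ be the de Rham
complex of its fiber at $\lambda\in\CC^*$, which is a perverse sheaf. For a local
system the module is given by the harmonic metric, so the notation agrees with
\S\ref{ss:twistor}. This class of modules is preserved by tensoring with the module of
a semisimple local system $L$, as that operation commutes with the nearby cycles in the
inductive definition. Up to Tate twists, the class is also preserved by the cohomology
modules of projective direct images. In particular these are flat over the
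$\lambda$--line, with semisimple fiber at $1$. It follows that
$\cK\mapsto\cK^\lambda$ respects direct sums, that ${}^pH^jRp_*(\cK\otimes L)$ is
semisimple, and that
\begin{equation}\label{eq:twistor}
  \big({}^pH^jRp_*(\cK\otimes L)\big)^\lambda\cong
  {}^pH^jRp_*(\cK^\lambda\otimes L^\lambda).
\end{equation}

We also note how to pass to the adjoint group $G_{\ad}$. The finite group
$H^1(X,Z(G))$ acts on $\Conn^d(X,G)$, with quotient $\Conn^d(X,G_{\ad})$. For a
morphism $f$ to $\Conn(Y,\GL_N)$, the direct sum
\begin{equation}\label{eq:norm}
  f'(E)=\bigoplus_{\chi\in H^1(X,Z(G))}f(\chi\cdot E)
\end{equation}
thus defines a morphism on $\Conn^d(X,G_{\ad})$.

\begin{theorem}\label{thm:kernel}
Assume that $\fg$ is simple, and put $n=(2g-2)(\dim G)^2+1$. For every morphism of
algebraic varieties
\[
  f:\Conn^d(X,G)\longto\Conn(Y,\GL_N)
\]
there is a semisimple perverse sheaf $\cK$ on $Y\times X^n$ such that
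$f(E)|_{Y^\circ}$ is a direct summand of $\Psi_\cK(E)$ for all $E\in\Conn^d(X,G)$.
\end{theorem}
\begin{proof}
By \eqref{eq:norm} we may assume that $G$ is adjoint. At the generic point of $M$, the
map $f$ is represented by a semisimple connection $V'$ on $Y$ over a finite extension
of $F$. The Galois conjugates of $V'$ are geometrically isomorphic to $V'$. Let $V_F$
be a simple summand of the restriction of scalars of $V'$ to $F$. After a finite
extension, $V_F$ embeds in a direct sum of copies of $V'$.

Let $\fo\subset F$ be the local ring of a prime divisor of $M^\circ$. The space
$\Conn(Y,\GL_N)$ is a good quotient of the fine moduli space of framed connections
\cite{Si2}, and $f$ is defined on $\Spec\fo$. So the closure of the orbit of $V'$ maps
onto $\Spec\fo$. Thus $V'$ extends over a discrete valuation ring dominating $\fo$ in
some finite extension of $F$. Intersecting $V_F$ with the resulting model of the direct
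sum gives a model of $V_F$ over $\fo$. It is flat over $\fo$ and carries a connection,
so it is locally free. Doing this for the finitely many divisors missed by a spreading
out of $V_F$, we see that $V_F$ is the generic member of a simple family $V$, in the
sense of Section \ref{sec:families}.

Apply Proposition \ref{prop:inversion} to each of these finitely many families, and let
$\cN$ be the direct sum of the resulting holonomic modules on $Y\times X^k\times X^n$.
All the data are defined over $k_0(\cH)$, for some countable algebraically closed
subfield $k_0\subset\CC$. A very general point of $\cH$ embeds $k_0(\cH)$ into $\CC$
over $k_0$. Hence for very general $E\in M$ and every irreducible summand $S$ of $f(E)$,
the connection $S\boxtimes\ad(E)^{\boxtimes k}$ is a subquotient of the relative de Rham
cohomology of $\cN\otimes\ad(E)^{\boxtimes n}$.

The analytic de Rham complex $\cK_1$ of $\cN$ is constructible, and the de Rham functor
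commutes with proper direct images and with tensoring by connections. Choose a dense
open subset of $Y\times X^k$ over which a stratification for $\cK_1$ is locally trivial,
and a point $x\in X^k$ such that $Y\times\{x\}$ meets it. By proper base change, the
restriction $\cK_2$ of $\cK_1$ to $Y\times\{x\}\times X^n$ produces $f(E)$ from $E$ for
very general $E$. By the long exact sequences, so does the direct sum $\cK_3$ of the
composition factors of the perverse cohomology sheaves of $\cK_2$. Lemma
\ref{lem:closed} extends this to all $E$. Since $\Psi_{\cK_3}(E)$ is semisimple,
$\cK=\cK_3^{\oplus N}$ has the required property.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be semisimple, let $G'$ be reductive, and let
\[
  f:\Conn^d(X,G)\longto\Conn(Y,G')
\]
be a morphism of algebraic varieties. Then $f$ is algebraic as a map from
$\Rep^d(X,G)$ to $\Rep(Y,G')$. Moreover, the map
\[
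  \hat f:\MDH^d(X,G)\longto\MDH(Y,G')
\]
over $\CC\PP^1$ which sends the twistor line through $E$ to the twistor line through
$f(E)$ is holomorphic.
\end{theorem}
\begin{proof}
By \eqref{eq:trivialization}, $\hat f$ is continuous. Its fiber over
$\lambda\in\CC^*$ is the map $f^\lambda$ of character varieties given by
$f^\lambda(E^\lambda)=f(E)^\lambda$. We show that every $f^\lambda$ is algebraic. The
case $\lambda=1$ is the first assertion.

Suppose first that $\fg$ is simple and $G'=\GL_N$. Take $\cK$ as in Theorem
\ref{thm:kernel}. For every irreducible summand $S$ of $f(E)$, the perverse sheaf
$S[\dim Y]$ is a composition factor, and hence a direct summand, of some
${}^pH^jRp_*(\cK\otimes\ad(E)^{\boxtimes n})$. By \eqref{eq:twistor}, $\cK^\lambda$
produces $f(E)^\lambda$ from $E^\lambda$. So $f^\lambda$ is algebraic, by Lemma
\ref{lem:closed}.

Next let $G$ be semisimple, still with $G'=\GL_N$. The morphism $f'$ in \eqref{eq:norm}
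is defined on a product of moduli spaces for simple groups. By the previous case,
$(f')^\lambda$ is algebraic in each variable separately. A separately regular function on
a product of complex affine varieties is regular \cite{Pa}, so $(f')^\lambda$ is
algebraic. The eigenvalues of monodromies of $f^\lambda(E)$ are among those of
$(f')^\lambda(E)$. So their traces are continuous and integral over
$\cO(\Rep^d(X,G))$, hence regular. For general $G'$, choose a faithful representation.
The coordinate ring of $\Rep(Y,G')$ is integral over that of $\Rep(Y,\GL_N)$, and the
same reasoning applies once more.

Let $\varphi$ be a regular function on $\Rep(Y,G')$. The continuous function
$\varphi(f^\lambda(E))$ on $\CC^*\times\Rep^d(X,G)$ is holomorphic on every fiber and on
every twistor line. On the open subset where \eqref{eq:trivialization} is a
diffeomorphism, these form two transverse smooth foliations. By Cauchy's formula the
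derivatives along both are continuous. So the function is $C^1$ there, with complex
linear differential. Thus $\hat f$ is holomorphic outside a proper closed analytic
subset. It is continuous and $\MDH^d(X,G)$ is normal, so it is holomorphic.
\end{proof}

In particular, wherever $f$ maps the hyper-K\"ahler locus to the hyper-K\"ahler locus,
its differential commutes with two anticommuting parallel complex structures $I_1,I_2$.
The symmetric form $\nabla df$ then satisfies
\[
  I_1I_2\nabla df(v,w)=\nabla df(I_1v,I_2w)=I_2I_1\nabla df(v,w).
\]
So it vanishes, and $f$ is totally geodesic.

\begin{corollary}\label{cor:torelli}
Let $X$ and $X'$ have genus at least three, and let $G$ and $G'$ be nontrivial,
connected and semisimple. If the varieties $\Conn^d(X,G)$ and $\Conn^{d'}(X',G')$ are
isomorphic, then $X\cong X'$. The automorphism group of the variety $\Conn^d(X,G)$ is
finite.
\end{corollary}
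\begin{proof}
Theorem \ref{thm:main}, applied to an isomorphism and to its inverse, gives a
biholomorphic map between the moduli spaces of Higgs bundles. By
\cite[Theorem 5.1]{BGH} and its proof, such a map identifies the moduli spaces of
semistable principal bundles inside them, and $X\cong X'$.

So $\Aut(\Conn^d(X,G))$ acts on the projective moduli space $\cM^d(X,G)$ of semistable
bundles. The action is faithful, because $\cM^d(X,G)$ corresponds to the
representations in a maximal compact subgroup, which are Zariski dense in
$\Rep^d(X,G)$. The group $\Aut(\cM^d(X,G))$ preserves the ample anticanonical class, so
it is a linear algebraic group. Its Lie algebra is zero by
\cite[Corollary III.3]{Fa}.
\end{proof}

\begin{corollary}\label{cor:general}
Fix $Y$, and let $X$ be a very general curve of genus $g\ge2$. Then every morphism
$\Conn^d(X,G)\longto\Conn(Y,G')$ is constant, for all $G$, $d$ and $G'$.
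\end{corollary}
\begin{proof}
Let $Y$ be defined over a countable algebraically closed field $k_0\subset\CC$, and let
the moduli point of $X$ be generic over $k_0$. A morphism $f$ spreads out to a family
$(X_s,f_s)$ over a smooth irreducible $k_0$--variety $S$, which dominates the moduli
space of curves. So $\pi_1(S(\CC))$ has image of finite index in the mapping class
group.

Let $\varphi$ be a regular function on $\Rep(Y,G')$. For $s$ in the universal covering
of $S(\CC)$, Theorem \ref{thm:main} shows that $\varphi\circ f_s$ is a regular function
on the fixed variety $\Rep^d(X,G)$. Its values are holomorphic in $s$. So the set of $s$
for which it lies in a given finite dimensional subspace is closed analytic. By Baire's
theorem, the functions $\varphi\circ f_s$ span a finite dimensional space. Hence so do
the translates of $\varphi\circ f$ under the mapping class group.

Restrict them to the space of representations of type $d$ in a maximal compact subgroup
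$G_c$. By \cite{PX}, applied to $G_c\times G_c$, the mapping class group acts
ergodically on the square of this space. So the action on the space itself is weakly
mixing, and a finite dimensional invariant space of $L^2$--functions consists of
constants. By Zariski density, $\varphi\circ f$ is constant.
\end{proof}

\begin{thebibliography}{BGHL}

\bibitem[Ba]{Ba} D. Baraglia, Classification of the automorphism and isometry groups
of Higgs bundle moduli spaces, \emph{Proc. London Math. Soc.} 112 (2016).

\bibitem[BBS]{BBS} D. Baraglia, I. Biswas and L. P. Schaposnik, Automorphisms of
$\CC^*$ moduli spaces associated to a Riemann surface, \emph{SIGMA} 12 (2016).

\bibitem[BGH]{BGH} I. Biswas, T. L. G\'omez and N. Hoffmann, Torelli theorem for the
Deligne--Hitchin moduli space, II, \emph{Doc. Math.} 18 (2013).

\bibitem[BGHL]{BGHL} I. Biswas, T. L. G\'omez, N. Hoffmann and M. Logares, Torelli
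theorem for the Deligne--Hitchin moduli space, \emph{Comm. Math. Phys.} 290 (2009).

\bibitem[BM]{BM} I. Biswas and V. Mu\~noz, Torelli theorem for moduli spaces of
$\SL(r,\CC)$--connections on a compact Riemann surface, \emph{Commun. Contemp. Math.}
11 (2009).

\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{Analytic $\cD$--modules and applications},
Kluwer, 1993.

\bibitem[dCZ]{dCZ} M. A. de Cataldo and S. Zhang, Projective completion of moduli of
$t$--connections on curves in positive and mixed characteristic, \emph{Adv. Math.} 401
(2022).

\bibitem[DG]{DG} R. Donagi and D. Gaitsgory, The gerbe of Higgs bundles,
\emph{Transform. Groups} 7 (2002).

\bibitem[DP]{DP} R. Donagi and T. Pantev, Langlands duality for Hitchin systems,
\emph{Invent. Math.} 189 (2012).

\bibitem[Dr]{Dr} V. Drinfeld, Two-dimensional $l$--adic representations of the
fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$,
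\emph{Amer. J. Math.} 105 (1983).

\bibitem[Fa]{Fa} G. Faltings, Stable $G$--bundles and projective connections,
\emph{J. Algebraic Geom.} 2 (1993).

\bibitem[Ga]{Ga} D. Gaitsgory, Outline of the proof of the geometric Langlands
conjecture for $\GL_2$, \emph{Ast\'erisque} 370 (2015).

\bibitem[HSS]{HSS} H.-C. Herbig, G. W. Schwarz and C. Seaton, When does the zero fiber
of the moment map have rational singularities?, \emph{Geom. Topol.} 28 (2024).

\bibitem[Ka]{Ka} M. Kashiwara, $B$--functions and holonomic systems,
\emph{Invent. Math.} 38 (1976).

\bibitem[La]{La} A. Langer, Semistable sheaves in positive characteristic,
\emph{Ann. of Math.} 159 (2004).

\bibitem[Lg]{Lg} S. G. Langton, Valuative criteria for families of vector bundles on
algebraic varieties, \emph{Ann. of Math.} 101 (1975).

\bibitem[Li]{Li} J. Li, The space of surface group representations,
\emph{Manuscripta Math.} 78 (1993).

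\bibitem[Mo1]{Mo1} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an
application to pure twistor $D$--modules, I, II, \emph{Mem. Amer. Math. Soc.} 185
(2007).

\bibitem[Mo2]{Mo2} T. Mochizuki, Wild harmonic bundles and wild pure twistor
$D$--modules, \emph{Ast\'erisque} 340 (2011).

\bibitem[Pa]{Pa} R. S. Palais, Some analogues of Hartogs' theorem in an algebraic
setting, \emph{Amer. J. Math.} 100 (1978).

\bibitem[PX]{PX} D. Pickrell and E. Z. Xia, Ergodicity of mapping class group actions
on representation varieties, I. Closed surfaces, \emph{Comment. Math. Helv.} 77 (2002).

\bibitem[PT]{PT} J. Pila and J. Tsimerman, Ax--Schanuel and the rank one
Riemann--Hilbert correspondence, arXiv:2610.09714.

\bibitem[Sa]{Sa} C. Sabbah, Polarizable twistor $\cD$--modules, \emph{Ast\'erisque} 300
(2005).

\bibitem[Sc]{Sc} C. Schnell, Holonomic $\cD$--modules on abelian varieties,
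\emph{Publ. Math. IH\'ES} 121 (2015).

\bibitem[Si1]{Si1} C. T. Simpson, Higgs bundles and local systems,
\emph{Publ. Math. IH\'ES} 75 (1992).

\bibitem[Si2]{Si2} C. T. Simpson, Moduli of representations of the fundamental group of
a smooth projective variety, I, II, \emph{Publ. Math. IH\'ES} 79, 80 (1994).

\bibitem[Si3]{Si3} C. T. Simpson, The Hodge filtration on nonabelian cohomology, in:
\emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part 2, 1997.

\bibitem[Si4]{Si4} C. T. Simpson, Subspaces of moduli spaces of rank one local systems,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).

\bibitem[Ue]{Ue} T. Ueda, On the neighborhood of a compact complex curve with
topologically trivial normal bundle, \emph{J. Math. Kyoto Univ.} 22 (1982/83).

\end{thebibliography}

\end{document}
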